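\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,amsfonts}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CW}{\mathcal W}
\newcommand{\CY}{\mathcal Y}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\II}{\mathrm{II}_1}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Maximal amenable masas]{Maximal amenable masas in nonamenable $\II$ factors and strong mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Popa showed in 1983 that the generator masa of a free group factor is maximal amenable. We prove that every nonamenable $\II$ factor with separable predual contains a maximal amenable masa, which can be chosen strongly mixing. Moreover, every diffuse amenable tracial von Neumann algebra with separable predual occurs as a maximal amenable subalgebra of every such factor. On the way, we show that a bounded number of unitaries, with a universal spectral gap, always witnesses the nonamenability of a $\II$ factor.
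\end{abstract}
\maketitle

\section{Introduction}

In 1967, Kadison asked whether each self-adjoint element of a $\II$ factor lies in a hyperfinite subfactor. Popa gave a negative answer by proving that the generator masa of $L(\F_n)$ is maximal amenable \cite{Po83}. Thus an amenable subalgebra may be abelian and still admit no amenable enlargement. This raises two questions. Which $\II$ factors contain a maximal amenable masa? Which algebras occur as maximal amenable subalgebras of a given factor?

Many examples have been found since. Ge showed that each diffuse amenable finite von Neumann algebra is maximal amenable in a suitable free product \cite{Ge96}. Shen found a maximal amenable masa in an infinite tensor product of free group factors, so McDuff factors are not excluded \cite{Sh06}. Further examples are the radial masa \cite{CFRW}, the cup subalgebra \cite{Br14}, masas in free Bogoliubov crossed products \cite{Ho14}, and the generator masas of $q$-Gaussian factors for small $|q|$ \cite{PSW}. Boutonnet and Carderi obtained examples from hyperbolic groups and from lattices \cite{BC17,BC15}. All of these rely on a particular presentation of the ambient factor.

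In an arbitrary $\II$ factor with separable predual, Popa's inductive method produces masas that are singular, and even coarse \cite{Po19,Po21}. That method works equally well in the hyperfinite factor $R$, so by itself it cannot give maximal amenability. To our knowledge, the two questions have remained open in general. We answer both.

\begin{Theorem}\label{Main}
Every nonamenable $\II$ factor with separable predual contains a maximal amenable masa. The masa can be chosen strongly mixing, with Lebesgue absolutely continuous left-right measure.
\end{Theorem}

\begin{Theorem}\label{AllTypes}
Let $M$ be a nonamenable $\II$ factor and $(Q,\tau)$ a tracial von Neumann algebra, both with separable predual. There is a trace preserving isomorphism of $Q$ onto a maximal amenable subalgebra of $M$ if and only if $Q$ is amenable and diffuse.
\end{Theorem}

Hence $R$ is the only $\II$ factor with separable predual that has no maximal amenable masa. The theorems apply, for instance, to all property (T) factors and to $N\bar\otimes R$ for every nonamenable $N$.

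Our criterion for strong mixing comes from Bikram and Mukherjee \cite{BM}. To show that a generator algebra $A$ in a $q$-deformed Araki-Woods algebra is a mixing masa, they take $x,y$ in a total subset of the orthocomplement of $A$ and estimate $T_{x,y}(a)=\E_A(xay)$ on successive levels of $A$. The estimates are summable, so $T_{x,y}$ is Hilbert-Schmidt. We build our levels one at a time, as finite partitions for which such summable estimates hold. We also apply a second test to the same total set, in which $a\in A$ is replaced by a Hilbert-Schmidt operator commuting with a level. The second test gives maximal amenability. Central vectors and central states were used for this purpose earlier in \cite{BC15,Oz15}.

In \cite{BM} the decay comes from the $q$-commutation relations. In our second test it comes from the following result.

\begin{Theorem}\label{Gap}
For every $\varepsilon>0$ there is an integer $K$, a power of $2$, such that every nonamenable $\II$ factor with separable predual contains unitaries $u_1,\dots,u_K$ with
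\[
\Big\Vert\frac1K\sum_{k=1}^K u_k\otimes\bar u_k\Big\Vert_{\min}\leq\varepsilon .
\]
\end{Theorem}

With $K$ depending on the factor, this goes back to Connes \cite{Co76} (see also \cite{Ha85}). The recent solution of the generator problem \cite{OA26} provides two generating unitaries, but its statement gives no bound on the gap. We need one $K$ that serves all corners of a factor. The proof uses Connes' passage to spectral projections \cite{Co76}, Popa's local construction of matrix units \cite{Po86}, the fourth moment case of the noncommutative Khintchine inequality \cite{LP86}, and quantum expanders \cite{Has07,Pi14}.

The paper is arranged as follows. Background material is in \S2, and Thm.~\ref{Gap} is proved in \S3. In \S4, we use it to refine a given partition. In \S5, we iterate the refinement and obtain a quantitative form of Thm.~\ref{Main}. Thm.~\ref{AllTypes} is deduced in \S6.

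\section{Preliminaries}

This section fixes notation and states the known results that we use. Von Neumann algebras have separable preduals, subalgebras are unital unless stated otherwise, and inner products are linear in the second variable.

\subsection{Finite dimensional subalgebras}
Let $(M,\tau)$ be a $\II$ factor. We write $\E_P$ for the trace preserving conditional expectation onto a subalgebra $P$, and $M\ominus P$ for its kernel. A \emph{partition} is a finite dimensional abelian subalgebra whose minimal projections, called \emph{atoms}, all have the same trace. A \emph{matrix subalgebra} is a subalgebra $D\cong M_m(\C)$. In this case $M=D\otimes(D'\cap M)$, and $D'\cap M$ is a $\II$ factor, which is nonamenable if $M$ is.

\begin{Lemma}\label{Approx}
Let $P\subseteq M$ be amenable and let $A_0\subseteq P$ be a partition. There are matrix subalgebras $D_k\supseteq A_0$ of $M$ such that $\norm{\E_P(x)}_2\leq\liminf_k\norm{\E_{D_k}(x)}_2$ for all $x\in M$.
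\end{Lemma}

\begin{proof}
By Connes' theorem \cite{Co76}, $P$ is generated by an increasing sequence of finite dimensional algebras. Shrink their matrix units slightly so that the minimal projections have rational trace. This gives matrix subalgebras $D_k\subseteq M$, of size divisible by $\dim A_0$, with $\norm{z-\E_{D_k}(z)}_2\to0$ for all $z\in P$. The atoms of $A_0$ are then approximated by the atoms of partitions of $D_k$ of the same dimension. After conjugating by unitaries that tend to $1$ in $\norm{\cdot}_2$, we may assume $A_0\subseteq D_k$. Finally, $\norm{\E_P(x)}_2^2=\lim_k\langle\E_P(x),\E_{D_k}(x)\rangle$, and the claim follows.
\end{proof}

\subsection{Free position}
Popa proved that the ultrapower $N^\omega$ of a $\II$ factor $N$ contains a Haar unitary free from $N$ \cite{Po95}. Computing a mixed moment of order four and lifting this unitary gives the following.

\begin{Lemma}\label{Free}
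Let $N$ be a $\II$ factor. Given finitely many projections $b,b'$ and elements $z$ of $N$, there is a unitary $w\in N$ for which all the numbers $\norm{(wbw^*)z(wb'w^*)}_2^2$ are as close as we wish to
\[
\tau(bb')\,|\tau(z)|^2+\tau(b)\tau(b')\norm{z-\tau(z)}_2^2 .
\]
\end{Lemma}

\subsection{Hilbert-Schmidt operators}
If a factor $N$ acts normally on $\CH$, then $\sum a_l\otimes\bar b_l$ acts on the Hilbert-Schmidt class $\HS(\CH)$ by $\xi\mapsto\sum a_l\xi b_l^*$. Its norm there is the minimal tensor norm, whatever $\CH$ is. We need Haagerup's inequality \cite{Ha85} (see also \cite[Ch.~7]{Pi03}):
\begin{equation}\label{CS}
\Big\Vert\sum a_l\otimes\bar b_l\Big\Vert\leq\Big\Vert\sum a_l\otimes\bar a_l\Big\Vert^{1/2}\Big\Vert\sum b_l\otimes\bar b_l\Big\Vert^{1/2}.
\end{equation}
We also need quantum expanders \cite{Has07,Pi14}. There are constants $d,m_0,C_0$ such that for each $m\geq m_0$, suitable unitaries $w_1,\dots,w_d\in M_m(\C)$ satisfy
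\begin{equation}\label{Expander}
\norm{a-\tau(a)}_2^2\leq C_0\sum_{k=1}^d\norm{w_ka-aw_k}_2^2,\qquad a\in M_m(\C).
\end{equation}

For a matrix subalgebra $P\subseteq M$, put $\xi_P=(\dim P)^{-1/2}e_P\in\HS(L^2(M))$, where $e_P$ is the Jones projection. It commutes with $P$. Writing $M=P\otimes(P'\cap M)$, one checks that for $x\in M$,
\begin{equation}\label{Jones}
\norm{x\xi_P}_{\HS}=\norm{\xi_Px}_{\HS}=\norm{x}_2,\qquad\langle\xi_Px,x\xi_P\rangle=\norm{\E_P(x)}_2^2 .
\end{equation}

\subsection{Mixing}
Let $A=L^\infty(X,\lambda)\subseteq M$ be diffuse. It is \emph{strongly mixing} if $\norm{\E_A(xa_ky)}_2\to0$ for all $x,y\in M\ominus A$ and all bounded weakly null sequences $(a_k)$ in $A$. Its left-right measure is \emph{Lebesgue absolutely continuous} if, for each $\zeta\perp L^2(A)$, the measure on $X\times X$ given by $a\otimes a'\mapsto\langle\zeta,a\zeta a'\rangle$ is absolutely continuous with respect to $\lambda\otimes\lambda$. For $x,y\in M$, let $T_{x,y}$ be the bounded operator $a\mapsto\E_A(xay)$ on $L^2(A)$. The next lemma is the tracial case of the criterion used in \cite{BM}.

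\begin{Lemma}\label{Criterion}
Let $\CY\subseteq M\ominus A$ be a self-adjoint subspace that is dense in $L^2(M)\ominus L^2(A)$. If $T_{x,y}$ is Hilbert-Schmidt for all $x,y\in\CY$, then $A$ is strongly mixing and its left-right measure is Lebesgue absolutely continuous.
\end{Lemma}

\begin{proof}
The measure attached to $y\in\CY$ has the kernel of $T_{y^*,y}$ as its density, and absolute continuity passes to $L^2$-limits of vectors. For $x,y\in\CY$, compactness gives $\norm{T_{x,y}(a_k)}_2\to0$. In general, approximate first $x$ and then $y$ in $\norm{\cdot}_2$.
\end{proof}

\section{Uniform Spectral Gap}

Here we prove Thm.~\ref{Gap}. We start from an almost optimal finite dimensional approximation of a single element. No larger matrix subalgebra can see the error term. This property survives linear operations on the matrix coefficients, and so the error can be spread over the whole factor.

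Throughout the section, $N$ is a nonamenable $\II$ factor. For a matrix subalgebra $D$, put $N_0=D'\cap N$ and fix an orthonormal basis $\CW$ of $D$ consisting of unitaries. If $y=\sum_{g\in\CW}g\otimes y_g\in D\otimes N_0$, then $\E_{N_0}(y^*y)=\sum y_g^*y_g$ and $\E_{N_0}(yy^*)=\sum y_gy_g^*$.

\begin{Lemma}\label{Residual}
Let $\delta>0$. There are a matrix subalgebra $D\cong M_m(\C)$ with $m\geq m_0$, and elements $y_g\in N_0$, $g\in\CW$, such that
\[
\sum_g(y_g^*y_g+y_gy_g^*)\leq1,\qquad\sum_g\norm{y_g}_2^2=\frac13,\qquad\sum_g\norm{\E_P(y_g)}_2^2\leq\delta
\]
for every amenable $P\subseteq N_0$.
\end{Lemma}

\begin{proof}
There are a matrix subalgebra $D_1$ and $x\in N$ with $\norm x\leq\frac12$ such that
\[
\eta=\inf\{\norm{x-\E_D(x)}_2: D\supseteq D_1\text{ a matrix subalgebra}\}>0.
\]
Otherwise we could build an increasing sequence of matrix subalgebras with dense union. Choose $D_2\supseteq D_1$ so that $y=x-\E_{D_2}(x)$ satisfies $\norm y_2^2\leq(1+\delta)\eta^2$. Then $\norm y\leq1$ and $\norm y_2\geq\eta$. For each matrix subalgebra $D\supseteq D_2$ we have $y-\E_D(y)=x-\E_D(x)$, so
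\begin{equation}\label{Optimal}
\norm{\E_D(y)}_2^2\leq\delta\eta^2 .
\end{equation}

Put $N_2=D_2'\cap N$ and $k=\E_{N_2}(y^*y+yy^*)$. Thus $0\leq k\leq2$ and $\tau(k)=2\norm y_2^2$. Fix $r\geq\max(m_0,2/\eta^2)$. Choose a partition of $N_2$ whose atoms $e_1,\dots,e_r$ commute with $k$, and numbers $2=t_0\geq\dots\geq t_r=0$, such that $t_le_l\leq ke_l\leq t_{l-1}e_l$. Complete the $e_l$ to a matrix subalgebra $D_3\cong M_r(\C)$ of $N_2$, and let $D=D_2\otimes D_3$. Then
\[
\E_{N_0}(y^*y+yy^*)=\E_{N_0}(k)\leq\frac1r\sum_{l=1}^rt_{l-1}\leq\tau(k)+\frac2r\leq3\norm y_2^2 .
\]
Let $y_g$ be the coefficients of $y/(\sqrt3\norm y_2)$. The first two assertions hold. For a matrix subalgebra $P\subseteq N_0$, the third is Eq.~\eqref{Optimal} applied to $D\otimes P$. Lemma~\ref{Approx} extends it to all amenable $P$.
\end{proof}

Removing a small corner turns the last inequality into one for Hilbert-Schmidt operators.

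\begin{Lemma}\label{HSestimate}
Let $0<\varepsilon<1$. There are $D\cong M_m(\C)$ with $m\geq m_0$, and elements $a_g\in N_0$, such that $\sum_g(a_g^*a_g+a_ga_g^*)\leq1$, $\sum_g\norm{a_g}_2^2\geq\frac14$, and
\[
\sum_g\Tr(\xi a_g\xi a_g^*)\leq\sqrt\varepsilon\,\norm\xi_{\HS}^2\quad\text{for all positive }\xi\in\HS(L^2(N_0)).
\]
\end{Lemma}

\begin{proof}
Apply Lemma~\ref{Residual} with $\delta=\varepsilon/12$. Let $S\subseteq N_0$ be a full matrix algebra with unit $e$, not necessarily $1$, and let $\E_S$ be the orthogonal projection onto it. Call $S$ \emph{rich} if $\sum_g\norm{\E_S(y_g)}_2^2>\varepsilon\tau(e)$. Take a maximal family of rich algebras $S_i$ with orthogonal units $e_i$, and put $f=1-\sum e_i$. The algebra $\C f\oplus\bigoplus S_i$ is amenable, so $\varepsilon\tau(1-f)\leq\delta$. That is, $\tau(1-f)\leq\frac1{12}$.

Put $a_g=fy_gf$. The first assertion is clear. The second follows from
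\[
\sum_g\norm{y_g-a_g}_2^2\leq\sum_g\big(\norm{(1-f)y_g}_2^2+\norm{y_g(1-f)}_2^2\big)\leq\tau(1-f).
\]

We claim that every finite rank projection $\Pi\leq f$ on $L^2(N_0)$ satisfies
\begin{equation}\label{Folner}
\sum_g\norm{\Pi a_g\Pi}_{\HS}^2\leq\varepsilon\Tr(\Pi).
\end{equation}
By approximation, assume that its range has an orthonormal basis $x_1,\dots,x_r\in fN_0$. Let $0<t<\tau(f)/r$. Apply Lemma~\ref{Free} to the elements $z-\tau(z)$, where $z$ runs over all $x_i^*x_j$ and $x_i^*a_gx_j$. We obtain a projection $p\in N_0$ of trace $t$ with $\norm{pzp-\tau(z)p}_2=O(t)$ for these $z$. The implied constants, here and below, do not depend on $t$.

Consider the row $Z=(x_1p,\dots,x_rp)$. Since $rt<\tau(f)$, we can write $Z=V|Z|$, where the row $V=(v_1,\dots,v_r)$ satisfies $v_i^*v_j=\delta_{ij}p$ and $VV^*\leq f$. As $|s-1|\leq|s^2-1|$ for $s\geq0$,
\[
\norm{Z-V}_2\leq\norm{Z^*Z-1_r\otimes p}_2=O(t).
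\]
Therefore $\tau(v_i^*y_gv_j)=\tau(v_i^*a_gv_j)=t\,\tau(x_i^*a_gx_j)+O(t^{3/2})$. The matrix algebra $S=\operatorname{span}\{v_iv_j^*\}$ has unit $VV^*\leq f$, of trace $rt$. By maximality it is not rich, so
\[
\varepsilon\geq\frac1{rt}\sum_g\norm{\E_S(y_g)}_2^2=\frac1{rt^2}\sum_{g,i,j}|\tau(v_i^*y_gv_j)|^2 .
\]
Letting $t\to0$ proves Eq.~\eqref{Folner}.

Now let $\xi\geq0$. Replacing it by $f\xi f$, assume $\xi=f\xi f$. Let $\lambda_i>0$ be its eigenvalues, with orthonormal eigenvectors $\phi_i$, and put $c_{ij}=\sum_g|\langle\phi_i,a_g\phi_j\rangle|^2$. Apply Eq.~\eqref{Folner} to $\Pi=1_{(s,\infty)}(\xi^2)$ and integrate over $s>0$. This gives
\[
\sum_{i,j}c_{ij}\min(\lambda_i,\lambda_j)^2\leq\varepsilon\norm\xi_{\HS}^2 .
\]
Since $\sum_j(c_{ij}+c_{ji})\leq1$, we also have $\sum c_{ij}\max(\lambda_i,\lambda_j)^2\leq\norm\xi_{\HS}^2$. By the Cauchy-Schwarz inequality, $\sum_g\Tr(\xi a_g\xi a_g^*)=\sum c_{ij}\lambda_i\lambda_j\leq\sqrt\varepsilon\norm\xi_{\HS}^2$.
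\end{proof}

\begin{proof}[Proof of Thm.~\ref{Gap}]
Apply Lemma~\ref{HSestimate} with the value $2^{-40}$. For $\omega_g\in\mathbb T$, put $z=\sum_g\omega_g\,g\otimes a_g$, so that $\norm z_2^2\geq\frac14$. Let $h=\sum a_g^*a_g$ and $h'=\sum a_ga_g^*$. If the $\omega_g$ are independent and uniformly distributed, the mean of $\tau((z^*z)^2)$ is
\[
\tau(h^2)+\tau(h'^2)-\sum_g\tau((a_g^*a_g)^2)\leq\tau(h+h')\leq1 .
\]
Fix phases with $\tau((z^*z)^2)\leq1$ and let $p=1_{[1/4,\infty)}(|z|)$. Then $\frac14\leq\frac1{16}+\tau(p)^{1/2}$, so $\tau(p)>\frac1{32}$. Choose unitaries $s_1,\dots,s_{32}\in N$ with $\sum s_lps_l^*\geq1$. Choose a unitary $v\in N$ with $z=v|z|$, and unitaries $w_1,\dots,w_d\in D$ as in Eq.~\eqref{Expander}.

Let $N=D\otimes N_0$ act on $\CH=\C^m\otimes L^2(N_0)$, and define $\beta$ by $(1+2\sqrt{C_0d})\beta=2^{-10}$. We claim that no positive unit vector $\xi\in\HS(\CH)$ satisfies $\norm{u\xi-\xi u}_{\HS}\leq\beta$ for all $u\in\{v,s_l,w_k\}$.

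Suppose $\xi$ does. Its average over conjugation by the unitary group of $D$ is a positive operator $\xi_0=1\otimes\xi_1$ with $\norm{\xi_0}_{\HS}\leq1$. By Eq.~\eqref{Expander}, $\norm{\xi-\xi_0}_{\HS}\leq\sqrt{C_0d}\,\beta$. Hence $\norm{\xi_0}_{\HS}\geq1-2^{-10}$, and $\xi_0$ commutes with $v$ and each $s_l$ up to $2^{-10}$. Now
\[
\norm{\xi_0}_{\HS}^2\leq\sum_l\norm{ps_l^*\xi_0}_{\HS}^2\leq32\big(\norm{p\xi_0}_{\HS}+2^{-10}\big)^2 ,
\]
so $\norm{p\xi_0}_{\HS}\geq\frac18$. As $|z|\geq p/4$, we get
\begin{equation}\label{Lower}
\langle v\xi_0,z\xi_0\rangle=\Tr(\xi_0|z|\xi_0)\geq2^{-8}.
\end{equation}
On the other hand, orthogonality of $\CW$ and Lemma~\ref{HSestimate} give
\[
\norm{z\xi_0}_{\HS}^2=m\Tr(\xi_1h\xi_1)\leq1,\qquad
\Tr(\xi_0z\xi_0z^*)=m\sum_g\Tr(\xi_1a_g\xi_1a_g^*)\leq2^{-20}.
\]
Consequently,
\[
|\langle\xi_0v,z\xi_0\rangle|\leq\Vert\xi_0^{1/2}v\xi_0^{1/2}\Vert_{\HS}\,\Vert\xi_0^{1/2}z\xi_0^{1/2}\Vert_{\HS}\leq2^{-10}.
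\]
Thus $|\langle v\xi_0,z\xi_0\rangle|\leq2^{-9}$. This contradicts Eq.~\eqref{Lower} and proves the claim.

List these $d+33$ unitaries and their adjoints, and add copies of $1$ until the length $K_0$ of the list is a power of $2$. Let $T$ be the average of $u\otimes\bar u$ over the list. For a positive unit vector $\xi$,
\[
\langle\xi,T\xi\rangle=1-\frac1{2K_0}\sum_u\norm{u\xi-\xi u}_{\HS}^2\leq1-\frac{\beta^2}{2K_0}=:\theta .
\]
The operator $T$ is self-adjoint and preserves positivity. Hence its norm can be computed on self-adjoint $\xi$, and for these $|\langle\xi,T\xi\rangle|\leq\langle|\xi|,T|\xi|\rangle$. Therefore $\norm T\leq\theta$. Neither $K_0$ nor $\theta<1$ depends on $N$. Finally, $T^j$ is an average of $K_0^j$ terms $u\otimes\bar u$, and $\norm{T^j}\leq\theta^j$. Take $j$ with $\theta^j\leq\varepsilon$.
\end{proof}

\section{Refinement of Partitions}

We now convert the unitaries of Thm.~\ref{Gap} into abelian subalgebras. The signs in the next proof come from the usual finite field construction of mutually unbiased bases.

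\begin{Lemma}\label{Transverse}
Let $N$ be a nonamenable $\II$ factor, $n\geq1$ and $\varepsilon>0$. For arbitrarily large $L$, there are partitions $B_1,\dots,B_n\subseteq N$ with $L$ atoms each, such that the following hold for $i\neq j$.
\begin{enumerate}
\item $\tau(bb')=L^{-2}$ for all atoms $b\in B_i$ and $b'\in B_j$.
\item If $N$ acts normally on $\CH$, and $\zeta',\zeta\in\HS(\CH)$ commute with $B_i,B_j$ respectively, then $|\langle\zeta',\zeta\rangle|\leq\varepsilon^2\norm{\zeta'}_{\HS}\norm\zeta_{\HS}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take $K$ from Thm.~\ref{Gap}. By repeating unitaries, it can be replaced by any larger power of $2$. Let $\F$ be the field with $K^n$ elements, $G=\F\times\F$ and $L=|G|$. Write $N=\mathbf B(\ell^2(G))\otimes N_0$. Since $K$ does not depend on the factor, we can now choose unitaries $u_1,\dots,u_K\in N_0$ such that $T=\frac1K\sum u_k\otimes\bar u_k$ has norm at most $\varepsilon$.

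Fix a bijection $k\mapsto(k_1,\dots,k_n)$ of $\F$ onto $\{1,\dots,K\}^n$, distinct elements $\lambda_1,\dots,\lambda_n\in\F$, and a nontrivial additive character $\psi:\F\to\{\pm1\}$. Let $e_g$, $g\in G$, be the diagonal matrix units, and let $C\subseteq\mathbf B(\ell^2(G))$ be the partition spanned by the translations. Put
\[
U_i=\sum_{(k,t)\in G}\psi(\lambda_ikt)\,e_{(k,t)}\otimes u_{k_i},\qquad B_i=U_iCU_i^* .
\]
For $i\neq j$, we have $V=U_i^*U_j=\sum_ge_g\otimes v_g$, where $v_{(k,t)}=\psi(\lambda kt)u_{k_i}^*u_{k_j}$ and $\lambda=\lambda_j-\lambda_i\neq0$.

(1) The atoms $f_\chi$ of $C$ are indexed by the characters of $G$. The element $f_\chi Vf_{\chi'}$ is a rank one partial isometry tensored with
\[
\frac1L\sum_{k,t}\psi(rk+st)\,v_{(k,t)}
\]
for some $r,s\in\F$. Summing over $t$ leaves only $k=s/\lambda$, so this is $|\F|^{-1}$ times a unitary. Hence $\tau(bb')=\norm{f_\chi Vf_{\chi'}}_2^2=L^{-1}|\F|^{-2}=L^{-2}$.

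(2) Write $\CH=\ell^2(G)\otimes\CH_0$. The operators $U_j^*\zeta U_j$ and $U_i^*\zeta'U_i$ commute with translations. So their $(g,g')$ entries have the form $\zeta(g-g')$ and $\zeta'(g-g')$, with values in $\HS(\CH_0)$. Thus
\[
\langle\zeta',\zeta\rangle=\sum_{s\in G}\Big\langle\zeta'(s),\sum_gv_{g+s}\,\zeta(s)\,v_g^*\Big\rangle,\qquad\norm\zeta_{\HS}^2=L\sum_s\norm{\zeta(s)}_{\HS}^2,
\]
and the norm of $\zeta'$ is given likewise. By Eq.~\eqref{CS}, for every $s$,
\[
\Big\Vert\frac1L\sum_gv_{g+s}\otimes\bar v_g\Big\Vert\leq\Big\Vert\frac1L\sum_gv_g\otimes\bar v_g\Big\Vert=\norm{T^*T}\leq\varepsilon^2 .
\]
The Cauchy-Schwarz inequality in $s$ finishes the proof.
\end{proof}

For $y\in M$ and nonzero projections $b,b'$, put
\[
\rho_y(b,b')=\frac{\norm{byb'}_2^2}{\tau(b)\tau(b')}.
\]

\begin{Proposition}\label{Refine}
Let $M$ be a nonamenable $\II$ factor. Let $A_0$ be a partition with atoms $p_1,\dots,p_n$, contained in a matrix subalgebra $D$. Let $\CF\subseteq M$ be finite and $\varepsilon>0$. There is a partition $A_1\supseteq A_0$ with the following properties.
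\begin{enumerate}
\item $\norm{\E_P(X)}_2\leq\varepsilon\norm X_2$ for every matrix subalgebra $P\supseteq A_1$ and every $X\in D$ with $\sum_ip_iXp_i=0$.
\item $|\rho_y(b,b')-\rho_y(p_i,p_j)|\leq\varepsilon$ for $y\in\CF$, $i\neq j$, and atoms $b\leq p_i$, $b'\leq p_j$ of $A_1$.
\item $\norm{\E_{A_1'\cap M}(y)-\E_{A_0'\cap D}(y)}_2\leq\varepsilon$ for $y\in\CF$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $N=D'\cap M$. Take $B_1,\dots,B_n\subseteq N$ from Lemma~\ref{Transverse}, with $L>\max_{y\in\CF}\norm y_2^2/\varepsilon^2$, and put $A_1=\bigoplus_ip_i\otimes B_i$. Conjugating all the $B_i$ by one unitary $w\in N$ preserves the conclusions of that lemma. We use this freedom for (2) and (3).

(1) Since $\E_P$ is $A_0$-bimodular, we may assume $X\in p_iDp_j$ with $i\neq j$. The operator $\xi=\xi_P$ commutes with $A_1$, and $X$ commutes with $N$. For $b\in B_j$,
\[
bX\xi=X(p_jb)\xi=X\xi p_jb=X\xi b .
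\]
So $X\xi$ commutes with $B_j$. Similarly, $\xi X$ commutes with $B_i$. By Eq.~\eqref{Jones} and Lemma~\ref{Transverse}(2),
\[
\norm{\E_P(X)}_2^2=\langle\xi X,X\xi\rangle\leq\varepsilon^2\norm X_2^2 .
\]

(2) Write $p_iyp_j=\sum_\alpha X_\alpha\otimes y_\alpha$, where $(X_\alpha)$ is an orthonormal basis of $p_iDp_j$ and $y_\alpha\in N$. For atoms $b\in B_i$ and $b'\in B_j$,
\[
\norm{(p_ib)y(p_jb')}_2^2=\sum_\alpha\norm{by_\alpha b'}_2^2 .
\]
If $i\neq j$, then $\tau(bb')=\tau(b)\tau(b')=L^{-2}$. By Lemma~\ref{Free}, we can choose $w$ so that each such sum is as close as we wish to $L^{-2}\norm{p_iyp_j}_2^2$. This gives (2).

(3) With the same notation for $i=j$, the $i$-th block of the difference in (3) is
\[
\sum_\alpha X_\alpha\otimes\sum_bb\,(y_\alpha-\tau(y_\alpha))\,b ,
\]
where $b$ runs over the atoms of $B_i$. By Lemma~\ref{Free}, the same $w$ can be chosen so that its squared norm is as close as we wish to
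\[
L^{-1}\sum_\alpha\norm{y_\alpha-\tau(y_\alpha)}_2^2\leq L^{-1}\norm{p_iyp_i}_2^2 .
\]
Sum over $i$ and use the choice of $L$.
\end{proof}

\section{Strong Mixing and Maximal Amenability}

Iterating Prop.~\ref{Refine} gives the following result, which contains Thm.~\ref{Main}.

\begin{Theorem}\label{Quantitative}
Let $M$ be a nonamenable $\II$ factor and $A_0\subseteq M$ a partition. There are partitions $A_0\subseteq A_1\subseteq\cdots$ that generate a masa $A$ with the following properties.
\begin{enumerate}
\item $A$ is strongly mixing, and its left-right measure is Lebesgue absolutely continuous.
\item For every $x\in M$,
\[
\lim_{m\to\infty}\ \sup\big\{\norm{\E_P(x)-\E_A(x)}_2: A_m\subseteq P\subseteq M,\ P\text{ amenable}\big\}=0 .
\]
\end{enumerate}
In particular, $A$ is maximal amenable.
\end{Theorem}

\begin{proof}
Let $(x_j)_{j\geq1}$ be $\norm\cdot_2$-dense in the self-adjoint part of $M$. To each odd $m$ assign a pair $(j,n)$ with $1\leq j\leq n\leq m$, so that every pair with $j\leq n$ occurs infinitely often. Once $A_m$ is defined, put
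\[
Y_{j,m}=x_j-\E_{A_m'\cap M}(x_j),\qquad\gamma_m(x)=\sup_D\norm{\E_D(x)}_2 ,
\]
where $D$ runs over the matrix subalgebras containing $A_m$. By Lemma~\ref{Approx}, $\norm{\E_P(x)}_2\leq\gamma_m(x)$ for every amenable $P\supseteq A_m$. Also, $\gamma_m(x)$ decreases with $m$ and is $1$-Lipschitz in $x$ for $\norm\cdot_2$.

We obtain $A_{m+1}$ from $A_m$ by Prop.~\ref{Refine}, with $\CF=\{x_1,\dots,x_m\}$, $\varepsilon=2^{-m}$, and a matrix subalgebra $D_m\supseteq A_m$ chosen as follows.
\begin{itemize}
\item If $m$ is even, $A_m$ is maximal abelian in $D_m$.
\item If $m$ is odd with assigned pair $(j,n)$, then $\norm{\E_{D_m}(Y_{j,n})}_2\geq\gamma_m(Y_{j,n})-2^{-m}$.
\end{itemize}
Let $A=(\bigcup_mA_m)''$.

\emph{$A$ is a masa.} For even $m\geq j$, Prop.~\ref{Refine}(3) gives
\[
\Vert\E_{A_{m+1}'\cap M}(x_j)-\E_{A_m}(x_j)\Vert_2\leq2^{-m}.
\]
In the limit, $\E_{A'\cap M}(x_j)=\E_A(x_j)$ for all $j$, so $A'\cap M=A$. The elements $Y_{j,n}$ are self-adjoint and orthogonal to $A$, and $Y_{j,n}\to x_j-\E_A(x_j)$ as $n\to\infty$. Hence $\CY=\operatorname{span}\{Y_{j,n}:j\leq n\}$ is dense in $L^2(M)\ominus L^2(A)$.

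\emph{Proof of (1).} Fix $Y=Y_{j,n}$ with $j\leq n$, and let $b,b'$ be atoms of $A_m$, $m\geq n$. If they lie under the same atom of $A_n$, then $\rho_Y(b,b')=0$. Otherwise $\rho_Y(b,b')=\rho_{x_j}(b,b')$. By Prop.~\ref{Refine}(2), the maximum of $\rho_Y$ over pairs of atoms grows by at most $2^{-m}$ in passing from $A_m$ to $A_{m+1}$. So it is bounded by a constant $C_Y$ independent of $m$.

Let $Y'$ be another such element. We have $|\tau(bYb'Y')|\leq\norm{bYb'}_2\norm{b'Y'b}_2$. Therefore, for large $m$, the compression of $T_{Y,Y'}$ to $L^2(A_m)$ has squared Hilbert-Schmidt norm
\[
\sum_{b,b'}\frac{|\tau(bYb'Y')|^2}{\tau(b)\tau(b')}\leq C_YC_{Y'}\sum_{b,b'}\tau(b)\tau(b')=C_YC_{Y'} .
\]
Thus $T_{Y,Y'}$ is Hilbert-Schmidt, and Lemma~\ref{Criterion} applies.

\emph{Proof of (2).} Fix $Y=Y_{j,n}$. In this paragraph, $m$ and $m'$ run over the odd integers to which $(j,n)$ is assigned. Put $X_m=\E_{D_m}(Y)\in D_m$. We have $pYp=0$ for every atom $p$ of $A_m$, and so $pX_mp=0$. If $m'>m$, then $D_{m'}\supseteq A_{m+1}$, and Prop.~\ref{Refine}(1) yields
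\[
|\langle X_m,X_{m'}\rangle|=|\langle\E_{D_{m'}}(X_m),Y\rangle|\leq2^{-m}\norm Y_2^2 .
\]
Let $\zeta$ be a weak cluster point of $(X_m)$ in $L^2(M)$. Then $|\langle X_m,\zeta\rangle|\leq2^{-m}\norm Y_2^2$ for all $m$, which forces $\zeta=0$. So $X_m\to0$ weakly, and $\norm{X_m}_2^2=\langle X_m,Y\rangle\to0$. By the choice of $D_m$, it follows that $\gamma_m(Y)\to0$.

By monotonicity, $\gamma_m(Y)\to0$ along all integers. Since $\gamma_m$ is a seminorm dominated by $\norm\cdot_2$ and $\CY$ is dense, $\gamma_m(y)\to0$ for every $y\in M\ominus A$. For $x\in M$ and amenable $P\supseteq A_m$,
\[
\norm{\E_P(x)-\E_A(x)}_2\leq\gamma_m(x-\E_A(x))+\norm{\E_A(x)-\E_{A_m}(x)}_2 .
\]
The right side tends to $0$, which proves (2).

Finally, if $P\supseteq A$ is amenable, then (2) gives $\E_P=\E_A$. Hence $P=A$.
\end{proof}

\section{Isomorphism Types}

It remains to prove Thm.~\ref{AllTypes}. We first restate Thm.~\ref{Quantitative}(2) in a form that tolerates arbitrary traces.

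\begin{Lemma}\label{Stable}
Let $M$ be a nonamenable $\II$ factor and let $p_1,\dots,p_n$ be projections with sum $1$. Let $\CF\subseteq M$ be a finite set of contractions and $0<\varepsilon<1$. There are $\delta>0$ and mutually orthogonal projections $b_1,\dots,b_r$, each under some $p_i$, with the following property. If $b_l'\leq b_l$ are projections with $\tau(b_l-b_l')\leq\delta$, and $P\subseteq M$ is amenable and contains all the $b_l'$, then for each $x\in\CF$ the element $\E_P(x)$ is within $\varepsilon$ of $\operatorname{span}\{b_l'\}$ in $\norm\cdot_2$.
\end{Lemma}

\begin{proof}
Choose $p_i'\leq p_i$ of rational trace so that $e_0=\sum p_i'$ satisfies $\norm{1-e_0}_2\leq\varepsilon/8$. Apply Thm.~\ref{Quantitative} to $e_0Me_0$, starting from a partition that contains the $p_i'$. We obtain a finer partition, with atoms $b_1,\dots,b_r$, such that $\E_{P_0}(e_0xe_0)$ is within $\varepsilon/2$ of $\operatorname{span}\{b_l\}$ whenever $x\in\CF$ and $P_0\subseteq e_0Me_0$ is amenable and contains the $b_l$. Let $\delta=\varepsilon^2/(64r)$.

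Given $b_l'$ and $P$, put $e=\sum b_l'$ and $P_0=ePe\oplus\bigoplus_l\C(b_l-b_l')$. This algebra is amenable and contains the $b_l$. Moreover, $e\E_P(x)e=e\E_{P_0}(e_0xe_0)$, which is within $\varepsilon/2$ of $\operatorname{span}\{b_l'\}$. Since $\norm{1-e}_2\leq\varepsilon/4$, we have $\norm{\E_P(x)-e\E_P(x)e}_2\leq\varepsilon/2$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{AllTypes}]
If an amenable subalgebra of $M$ has a minimal projection $p$, then adjoining a diffuse abelian subalgebra of $pMp$ gives a larger amenable algebra. So the conditions are necessary.

Conversely, let $Q$ be amenable and diffuse. By \cite{Co76}, it is generated by an increasing sequence of finite dimensional subalgebras $Q_k$. As $Q$ is diffuse, the largest trace of a minimal projection of $Q_k$ tends to $0$. Let $(x_j)$ be $\norm\cdot_2$-dense in the unit ball of $M$. We construct integers $k_1<k_2<\cdots$ and compatible trace preserving embeddings $\iota:Q_{k_m}\to M$ such that
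\begin{equation}\label{Induction}
\operatorname{dist}_2\big(\E_P(x_j),\iota(Q_{k_m})\big)\leq1/m\quad\text{for }j\leq m\text{ and all amenable }P\supseteq\iota(Q_{k_m}).
\end{equation}
For $m=1$ any embedding will do. We use the standard fact that a trace preserving embedding of a finite dimensional algebra into a $\II$ factor extends to every larger finite dimensional tracial algebra.

Suppose $\iota$ is defined on $Q_{k_m}$, and identify this algebra with its image. Let $(e^i_{st})$ be matrix units for it, and put $p_i=e^i_{11}$ and $p=\sum p_i$. Apply Lemma~\ref{Stable} in $pMp$, with a small $\varepsilon$, to the elements $e^i_{1s}x_je^{i'}_{t1}$ for $j\leq m+1$. Let $b_l\leq p_{i(l)}$ and $\delta$ be the result, with $\delta$ rescaled to the trace of $M$.

Choose $k_{m+1}>k_m$ so that all minimal projections of $Q_{k_{m+1}}$ have trace less than $\delta$. This algebra then contains mutually orthogonal projections $c_l\leq p_{i(l)}$ with $\tau(b_l)-\delta\leq\tau(c_l)\leq\tau(b_l)$. Pick $b_l'\leq b_l$ in $M$ with $\tau(b_l')=\tau(c_l)$. Extend $\iota$ to the algebra generated by $Q_{k_m}$ and the $c_l$ by setting $\iota(c_l)=b_l'$, and then extend it to $Q_{k_{m+1}}$. For amenable $P\supseteq\iota(Q_{k_{m+1}})$,
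\[
\E_P(x_j)=\sum_{i,i',s,t}e^i_{s1}\,\E_{pPp}\big(e^i_{1s}x_je^{i'}_{t1}\big)\,e^{i'}_{1t}.
\]
The number of terms was fixed before $\varepsilon$ was chosen. So Lemma~\ref{Stable} gives Eq.~\eqref{Induction} for $m+1$, provided $\varepsilon$ is small enough.

The map $\iota$ extends to a normal trace preserving embedding of $Q$. If $P\supseteq\iota(Q)$ is amenable, then Eq.~\eqref{Induction} shows that $\E_P(x_j)\in\iota(Q)$ for all $j$. Hence $P=\iota(Q)$.
\end{proof}

\begin{Remark}
The proof of Thm.~\ref{Quantitative} controls amenable algebras that contain the partitions $A_m$. It does not show that $A$ contains every amenable subalgebra having diffuse intersection with it, and we leave open whether every nonamenable $\II$ factor has a masa with this stronger property.
\end{Remark}

\end{document}
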